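\documentclass[a4paper,10pt]{amsart}

\usepackage{geometry}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{conjecture}{Conjecture}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\ind}{\mathbf{1}}

\title{Coloring hypergraphs with no $K_t$-minor using fewer than $7t$ colors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $g(t)$ and $h(t)$ be the largest chromatic numbers of a graph and of a hypergraph with no $K_t$-minor, respectively. Steiner proved that $\lceil\frac32(t-1)\rceil\le h(t)\le 2g(t)$ and conjectured that the lower bound is exact. By a recent theorem of Postle and Wood, his upper bound gives $h(t)\le 60(t-1)$. We prove that
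$$h(t)\le \left(5+\sqrt3+o(1)\right)t,$$
where $5+\sqrt3<6.74$. The improvement comes from a new and short proof of the linear Hadwiger conjecture for graphs, which lowers the asymptotic constant from $30$ to $\frac12(5+\sqrt3)<3.37$. It follows that, for all large $t$:
\begin{itemize}
\item every graph of chromatic number above $7kt$ has a $K_t$-minor model with $k$-edge-connected branch-sets,
\item every digraph of dichromatic number above $7t$ has a strong complete minor of order $t$,
\item every graph of chromatic number above $7t$ has an odd $K_t$-minor.
\end{itemize}
\end{abstract}

\maketitle

\section{Preliminaries}

This section collects our notation. All graphs and hypergraphs are finite, and hyperedges have at least two vertices. The \emph{chromatic number} $\chi(H)$ of a hypergraph $H$ is the least number of colors in a vertex coloring with no monochromatic hyperedge. A non-empty vertex set is \emph{connected} if, however it is split into two non-empty parts, it contains a hyperedge meeting both. Disjoint sets $X,Y$ are \emph{adjacent} if some hyperedge inside $X\cup Y$ meets both of them. A \emph{$K_t$-minor model} consists of $t$ disjoint, connected and pairwise adjacent sets, its \emph{branch-sets}. We say that $H$ has a \emph{$K_t$-minor} if it has such a model. For graphs these are the usual notions.

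In a graph, $N(X)$ is the set of vertices outside $X$ with a neighbor in $X$, and $e(A,B)$ is the number of edges between disjoint sets $A$ and $B$. Given a list $L(v)$ of colors for each vertex, an \emph{$L$-coloring} is a proper coloring in which every $v$ gets a color from $L(v)$. A \emph{$p$-random} subset contains each element $v$ independently with probability $p(v)$. We write $w(X):=\sum_{v\in X}w(v)$ and $x_+:=\max\{x,0\}$. Logarithms are natural unless a base is shown.

We use the minimax theorem and the inequalities of Chernoff, Hoeffding, McDiarmid and Efron--Stein in their standard forms. We also use the local lemma: if each of finitely many events has probability at most $1/(eD)$ and is mutually independent of all but at most $D-1$ of the others, then with positive probability none of them occurs.

\section{Introduction}

Write $g(t)$ for the largest chromatic number of a graph with no $K_t$-minor. Hadwiger~\cite{hadwiger} conjectured in 1943 that $g(t)=t-1$. Steiner~\cite{steiner} extended the problem to hypergraphs. He showed that the corresponding maximum $h(t)$ over all hypergraphs is finite, and bounded it as follows.

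\begin{theorem}[Steiner~\cite{steiner}]\label{thm:steiner}
For every $t\ge2$ we have $\left\lceil\frac32(t-1)\right\rceil\le h(t)\le 2g(t)$.
\end{theorem}

\begin{conjecture}[Steiner~\cite{steiner}]\label{con:steiner}
For every $t\ge2$ we have $h(t)=\left\lceil\frac32(t-1)\right\rceil$.
\end{conjecture}

At the time, Theorem~\ref{thm:steiner} and a result of Delcourt and Postle~\cite{del} gave $h(t)=O(t\log\log t)$. Much has changed in 2026. Hadwiger's conjecture was disproved by OpenAI~\cite{openai1}, and a modification due to Ryan (see~\cite[Section~1.1]{pw}) shows that $\limsup g(t)/t\ge\frac32$. In the other direction, Norin and Steiner~\cite{ns} proved the linear Hadwiger conjecture $g(t)=O(t)$, and OpenAI~\cite{openai2} proved its list version. Postle and Wood~\cite{pw} then obtained $g(t)\le200(t-1)$, which they improved to $30(t-1)$. The best upper bound for hypergraphs known to us is therefore $h(t)\le60(t-1)$.

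\medskip

\paragraph{\textbf{New results.}} Our main result reduces the asymptotic constant from $60$ to less than $6.74$.

\begin{theorem}\label{thm:main}
Every hypergraph with no $K_t$-minor is $(5+\sqrt3+o(1))t$-colorable. In particular, $h(t)<7t$ for all sufficiently large $t$.
\end{theorem}

We deduce it, by means of Theorem~\ref{thm:steiner}, from the following bound for graphs. Its proof does not use any earlier linear bound on $g(t)$.

\begin{theorem}\label{thm:graphs}
We have $g(t)\le\left(\frac{5+\sqrt3}{2}+o(1)\right)t$.
\end{theorem}

For small graphs the constant is lower by one.

\begin{proposition}\label{prop:small}
Every graph with no $K_t$-minor and at most $t^{1.001}$ vertices is $\left(\frac{3+\sqrt3}{2}+o(1)\right)t$-colorable.
\end{proposition}

These results fall short of Conjecture~\ref{con:steiner} by a factor of about $4.5$. We do not lower the factor $2$ in Theorem~\ref{thm:steiner}, and we gain nothing for small $t$; in particular, we do not decide whether $h(3)=3$. Note that the conjecture would also improve the bound $2(t-1)$ of Reed and Seymour~\cite{rs} on the \emph{fractional} chromatic number of graphs with no $K_t$-minor.

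The proof has three steps. First, we randomize the argument of Reed and Seymour, whose eggs and yolks we borrow. Each step of our process examines only about $\sqrt t$ eggs and a small fresh sample of vertices. This forces the resulting fractional coloring of a small graph to be well spread. Second, a second moment calculation rounds such a fractional coloring with almost no loss. Third, we divide the colors into palettes and cut the graph into small pieces, in a different way for each palette. Every vertex then picks a palette in which it is not close to a cut. This costs only $(1+o(1))t$ further colors.

The strategy of reducing to small graphs is due to Delcourt and Postle~\cite{del}, although our reduction is different and needs no linkages. Norin and Steiner~\cite{ns} also round fractional colorings, and sampling from fractional colorings is central to the work of Liu and Luo and of OpenAI (see~\cite[Section~2]{pw}). Our second moment calculation is in the spirit of the work on spread measures in~\cite{fknp}. We credit further ideas where they are used.

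\medskip

\paragraph{\textbf{Applications.}} Theorems~\ref{thm:main} and~\ref{thm:graphs} sharpen several results on stronger kinds of complete minors. The definitions are recalled in Section~\ref{sec:applications}.

\begin{corollary}\label{cor:applications}
The following hold for all sufficiently large $t$.
\begin{enumerate}[(a)]
\item For every $k\ge1$, every graph $G$ with $\chi(G)>7kt$ has a $K_t$-minor model whose branch-sets are $k$-edge-connected and are pairwise joined by at least $k$ edges.
\item Every digraph with no strong complete minor of order $t$ has dichromatic number at most $7t$.
\item Every graph with no odd $K_t$-minor is $7t$-colorable.
\end{enumerate}
\end{corollary}

\paragraph{\textbf{Structure of the paper.}} Section~\ref{sec:small} deals with small graphs. In Section~\ref{sec:large} we pass to graphs of arbitrary order and prove Theorems~\ref{thm:main} and~\ref{thm:graphs}. Corollary~\ref{cor:applications} is derived in Section~\ref{sec:applications}.

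\section{Proof of Proposition~\ref{prop:small}}\label{sec:small}

In this section and the next, we fix $0<\eps\le\frac1{100}$ such that $1/\eps$ is an integer, and we assume that $t$ is sufficiently large in terms of $\eps$. Put
$$\lambda:=t^{1/1000},\qquad \sigma:=\sqrt3-1,\qquad \rho:=\frac{\sigma}{1+\sigma}.$$
Then $1/\rho=\frac12(3+\sqrt3)$ and $\frac25<\rho<\frac37$. We will use the identities $1+\frac\sigma2=\frac1\sigma$ and $\sigma^2(3+\sigma)=2$.

We begin with two lemmas about a graph $G$ with non-negative vertex weights $w$. An \emph{egg} is a connected set $Y$ together with an independent subset $J$, its \emph{yolk}, such that $w(J)\ge\rho\, w(Y)$, or equivalently $w(J)\ge\sigma w(Y\setminus J)$. A \emph{fork} is either a single vertex $y$, or the vertex set of an induced path $yzu$ with $w(z)\le\sigma\min\{w(y),w(u)\}$. Its set of \emph{tips} is $\{y\}$ or $\{y,u\}$, respectively. A fork $Y$ with set of tips $J$ satisfies $w(Y)\le(1+\frac\sigma2)w(J)=w(J)/\sigma$.

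\begin{lemma}\label{lem:dichotomy}
Let $S$ be a connected set, and let $\mathcal F$ be a family of sets each of which meets $S$. Then $S$ contains
\begin{enumerate}[(a)]
\item an egg which meets some $F\in\mathcal F$ while its yolk is disjoint from $F$, or
\item a fork whose set of tips meets every member of $\mathcal F$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that (a) fails. Let $Y\subseteq S$ be a minimal connected set meeting every member of $\mathcal F$. If $|Y|=1$ then (b) holds, so let $|Y|\ge2$. Call $y\in Y$ an \emph{end} if $Y\setminus\{y\}$ is connected. By minimality, each end is the only vertex of $Y$ in some member of $\mathcal F$. Since (a) fails,
\begin{equation}\label{eq:ends}
\text{every egg inside $Y$ which contains an end has that end in its yolk.}
\end{equation}

Let $P=y_1\dots y_k$ be a shortest path in $G[Y]$ between two distinct ends. We show that $k=3$. If $k\notin\{3,5\}$, then $P+y_1y_k$ is an edge, an even cycle or an odd cycle of length at least $7$, so its fractional chromatic number is at most $\frac73$. It thus has an independent set of weight at least $\frac37w(V(P))$. This set omits $y_1$ or $y_k$, contradicting~\eqref{eq:ends}.

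If $k=5$, put $A:=w(y_1)+w(y_5)$, $B:=w(y_2)+w(y_4)$ and $E:=A+2w(y_3)$. By~\eqref{eq:ends}, $\{y_2,y_4\}$ is not a yolk for $y_1y_2y_3y_4$, and neither $\{y_3,y_5\}$ nor $\{y_2,y_5\}$ is a yolk for $P$. Adding each of these three inequalities to its mirror image gives
$$2B<\sigma E,\qquad E<\sigma(A+2B),\qquad A+B<\sigma(E+B).$$
Hence $E<\sigma^2(E+B)+\sigma B\le\frac12\sigma^2(3+\sigma)E=E$, a contradiction.

So any two ends are at distance exactly two in $G[Y]$. In particular, no two ends are adjacent, so $G[Y]$ has a cut vertex and each of its end-blocks is a pendant edge. All pendant vertices have the same neighbor $z$, and so $G[Y]$ is a star with center $z$ and at least two leaves. For each leaf $y$, \eqref{eq:ends} applied to $\{y,z\}$ gives $w(z)<\sigma w(y)$. Let $y$ be a lightest leaf. If there were at least two other leaves, they would form a yolk for $Y$, as $2\ge\sigma(1+\sigma)$, contradicting~\eqref{eq:ends}. Thus $Y$ is a fork. Finally, no member of $\mathcal F$ meets $Y$ only in $z$, since otherwise the egg $\{y,z\}$ with yolk $\{y\}$ satisfies (a). This proves (b).
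\end{proof}

\begin{lemma}\label{lem:join}
Let $Y,Y'$ be forks inside a connected set $S$, with sets of tips $J,J'$. Then $S$ contains an egg which contains $J\cup J'$.
\end{lemma}

\begin{proof}
Suppose first that $Y\cup Y'$ is not connected. Let $r_1,\dots,r_k$ be the inner vertices of a shortest path from $Y$ to $Y'$ in $G[S]$, so that $k\ge1$, and put $X:=Y\cup Y'\cup\{r_1,\dots,r_k\}$. In the sequence $J,\{r_1\},\dots,\{r_k\},J'$ only consecutive sets can be adjacent. Therefore the union $A_0$ of the sets in even positions, the union $A_1$ of those in odd positions, and $A_2:=J\cup J'$ are independent. As $1-\rho=\rho/\sigma$,
$$\rho\, w(A_0)+\rho\, w(A_1)+(1-2\rho)w(A_2)=\rho\sum_i w(r_i)+\frac\rho\sigma\, w(J\cup J')\ge\rho\, w(X).$$
So one of the three sets is a yolk for $X$.

Now suppose that $Y\cup Y'$ is connected, and that $w(J')\le w(J)$. Let $J'':=J'\setminus(J\cup N(J))$. Put $X:=Y\cup J'$ if $J''=\emptyset$, and $X:=Y\cup Y'$ otherwise. Then $X$ is connected and $J\cup J''$ is independent. The remaining vertices of $X$ have total weight at most $\frac\sigma2w(J)+w(J')+\sigma w(J'')\le w(J\cup J'')/\sigma$, as required.
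\end{proof}

We will apply these lemmas inside small random samples. Put $\delta:=\lambda^{-4}$ and $q:=\lambda^{16}/t$.

\begin{lemma}\label{lem:sample}
Let $C$ be a vertex set with $t/\lambda^3\le|C|\le\lambda t$ such that $e(A,B)\ge\delta|A||B|$ for every partition $C=A\cup B$. With probability at least $1-t^{-10}$, a $q$-random subset $S$ of $C$ is connected and satisfies $C\subseteq S\cup N(S)$ and $|S|\le2\lambda^{17}$.
\end{lemma}

\begin{proof}
The bound on $|S|$ follows from Chernoff's inequality. Let $k:=\lceil3\delta^{-1}\log t\rceil$. We may assume that $S$ contains $k$ independent $(q/k)$-random subsets of $C$, and we reveal them in turn. We grow a connected set $Y\subseteq S$, starting with one vertex of the first subset. Put $A:=C\cap(Y\cup N(Y))$ and $B:=C\setminus A$. By the hypothesis for a single vertex, $|A|\ge\delta|C|$. If $B\ne\emptyset$, then at least $\delta|A|/2\ge\delta^2|C|/2$ vertices of $A$ have at least $\delta|B|/2$ neighbors in $B$. We add to $Y$ one such vertex from the next subset.

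Each of the $k$ steps fails with probability at most $\exp(-q\delta^2|C|/(2k))\le\exp(-\lambda/(8\log t))$. If none fails, then at the end $|B|\le(1-\delta/2)^{k-1}\lambda t<1$. Thus $Y$ dominates $C$, and so $S$ is connected and dominates $C$.
\end{proof}

The next lemma is the heart of the proof. Put $\theta:=t^{-0.45}$.

\begin{lemma}\label{lem:spread}
Let $G=(V,E)$ be a graph with no $K_t$-minor and $n\le\lambda t$ vertices. There is a random independent set $I$ of $G$ such that
\begin{enumerate}[(i)]
\item $|I|\le\lambda^{19}$ always,
\item $\Prob(A\subseteq I)\le t^{-1/2}\theta^{|A|}$ for every non-empty $A\subseteq V$, and
\item $\Prob(v\in I)\ge(\rho-2\eps)/t$ for all but at most $t/(\eps\lambda)$ vertices $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
The distributions satisfying (i) and (ii) form a compact convex set. We show that for each $w\in[0,1]^V$ one of them satisfies
\begin{equation}\label{eq:goal}
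\E\, w(I)\ge\frac{(\rho-\eps)w(V)}{t}-\frac1\lambda .
\end{equation}
By the minimax theorem, a single distribution then satisfies~\eqref{eq:goal} for all $w$. Taking for $w$ the indicator function of the vertices with $\Prob(v\in I)<(\rho-2\eps)/t$ gives (iii).

Fix $w$, and call a set \emph{sparse} if it spans at most $2t^2/\lambda^2$ edges. Suppose that some sparse set $Z$ has $w(Z)\ge\eps w(V)$. Take a $\frac1{\eps t}$-random subset of $Z$, discard it if it has more than $\lambda^{19}$ vertices, and otherwise delete one endpoint of each edge inside it. The resulting set $I$ satisfies (i) and (ii), and $\E\, w(I)\ge w(V)/t-2/(\eps\lambda)^2-t^{-1}$, which gives~\eqref{eq:goal}. So we may assume that every sparse set has weight less than $\eps w(V)$.

\medskip

\textbf{The process.} Put $K:=\lceil(1+\eps)t\rceil$. We maintain a partition of $V$ into eggs, \emph{cells} and a \emph{waste set} $Z$. Every egg has a color in $[K]$. Every cell $C$ carries a family $\mathcal K(C)$ of pairwise adjacent eggs of distinct colors. As $G$ has no $K_t$-minor, $|\mathcal K(C)|<t$. Initially $V$ is the only cell, and its family is empty.

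The process runs in rounds. Each round opens one new egg, which is empty at first and may stay so. We count these empty sets as eggs, but they never belong to a family. A round consists of one or two \emph{trials}, and each trial \emph{tests} some eggs. The \emph{load} of an egg $X$ is $|X|+a(X)/\sqrt t$, where $a(X)$ is the number of trials that have tested $X$ so far. Before each round we apply the following rules for as long as possible.
\begin{enumerate}[(R1)]
\item If a cell has a partition $A\cup B$ with $e(A,B)<\delta|A||B|$, replace it by the two cells $A$ and $B$, which both inherit its family. We say that the edges between $A$ and $B$ are \emph{cut}.
\item Remove $X$ from $\mathcal K(C)$ if $|N(X)\cap C|<\delta|C|$, or if the load of $X$ exceeds $\lambda^{18}$.
\item If a cell has fewer than $t/\lambda^3$ vertices, move it to $Z$.
\end{enumerate}
If no cell is left, the process ends. Otherwise we choose a cell $C$ and play a round as follows.

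Open an empty egg $X^*$, and choose its color uniformly among the at least $\eps t$ colors which do not appear in $\mathcal K(C)$. Choose $\mathcal T\subseteq\mathcal K(C)$ with $|\mathcal T|\le\lceil3\sqrt t\log t\rceil$ which has the following property: every set $J\subseteq C$ with $|J|\le2$ that is adjacent to all eggs in $\mathcal T$ is adjacent to all but at most $\sqrt t$ eggs in $\mathcal K(C)$. Such a family exists, because sampling $\lceil3\sqrt t\log t\rceil$ members of $\mathcal K(C)$ with repetition fails for a given $J$ with probability at most $t^{-3}$.

The first trial tests $X^*$ and the eggs in $\mathcal T$. It draws a $q$-random \emph{sample} $S\subseteq C$ and applies Lemma~\ref{lem:dichotomy} to $S$ and the sets $N(X)$ with $X\in\mathcal T$. In case (a) we get an egg $Y\subseteq S$ and some $X\in\mathcal T$ which is adjacent to $Y$ but not to its yolk. We then \emph{extend} $X$ by moving $Y$ from $C$ into $X$ and uniting the yolks, and the round ends. In case (b) we get a fork with set of tips $J$. Let $\mathcal T'$ consist of the at most $\sqrt t$ eggs in $\mathcal K(C)$ which are not adjacent to $J$.

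The second trial tests $X^*$ and the eggs in $\mathcal T'$. It draws a fresh $q$-random sample $S'\subseteq C$ and applies Lemma~\ref{lem:dichotomy} to $S'$ and the sets $N(X)$ with $X\in\mathcal T'$. In case (a) we extend an egg of $\mathcal T'$ as before. In case (b) we get a second fork, with set of tips $J'$. Since $S\cup S'$ is connected, Lemma~\ref{lem:join} gives an egg inside $S\cup S'$ which contains $J\cup J'$. It is adjacent to every member of $\mathcal K(C)$. We remove it from $C$, let it be $X^*$, and add it to $\mathcal K(C)$.

The process is \emph{aborted} as soon as a sample violates the conclusion of Lemma~\ref{lem:sample} or misses $N(X)$ for some $X\in\mathcal K(C)$. There are at most $n$ rounds, and $q|N(X)\cap C|\ge\lambda^9$ by (R2) and (R3). So the process is aborted with probability at most $t^{-5}$.

All choices other than the samples and the colors are made by fixed rules which ignore the colors. Consequently,
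\begin{equation}\label{eq:colors}
\text{given all samples, two distinct eggs have the same color with probability at most }\tfrac1{\eps t}.
\end{equation}
In one round, the load of an egg grows by at most $4\lambda^{17}+1$, so by (R2) no load exceeds $2\lambda^{18}$. The sum of all loads is at most $n+8n\log t\le\lambda^2t$. At most $\delta n^2/2$ edges are cut, as each pair of vertices is separated at most once. Hence $Z$ spans at most $\delta n^2/2+nt/\lambda^3$ edges and is sparse. Unless the process is aborted, the final yolks therefore have total weight at least $\rho(1-\eps)w(V)$.

Call a pair $(X,v)$ \emph{risky} if, at the start of the round in which $v$ enters an egg, $v$ lies in $N(X)$ but $X$ is not in the family of the cell of $v$. In this case $v$ enters an egg other than $X$.

\medskip

\textbf{Claim 1.} There are at most $2t^2/\lambda^2$ risky pairs.

\begin{proof}[Subproof]
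Let $(X,v)$ be risky, and let $u$ be a neighbor of $v$ that entered $X$ in an earlier round. If $u$ and $v$ were then in different cells, the edge $uv$ was cut. This accounts for at most $\delta n^2/2$ pairs. Otherwise $X$ was in the family of the cell of $v$ after that round, and was later removed from it by (R2). An egg is added to a family only in the round that creates it, so the cells from whose families a given egg is removed are pairwise disjoint. Removals for lack of neighbors thus account for at most $\delta n$ pairs per non-empty egg, and $\delta n^2$ in total. Finally, at most $t/\lambda^{16}$ eggs ever have load above $\lambda^{18}$, and each of them is in at most $n$ pairs.
\end{proof}

For $c\in[K]$, let $I_c$ be the union of the final yolks of color $c$, after deleting each vertex $v$ for which some risky pair $(X,v)$ has $X$ of color $c$. If the process is aborted, or if the eggs of color $c$ have total load above $\lambda^{19}$, we put $I_c:=\emptyset$ instead. Let $I:=I_c$ for a uniformly random $c\in[K]$. Then (i) holds.

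Each $I_c$ is independent. Indeed, yolks are independent, so suppose that $uv$ is an edge between distinct eggs of color $c$, where $u$ entered its egg $X$ first. The eggs in a family have distinct colors, so $(X,v)$ is risky and $v$ was deleted.

By Claim~1 and~\eqref{eq:colors}, risky pairs cause at most $2t/(\eps\lambda^2)$ deletions in expectation. Given the samples and an egg, the other eggs of its color have expected total load at most $\lambda^2/\eps$, again by~\eqref{eq:colors}. By Markov's inequality, its color has total load above $\lambda^{19}$ with probability at most $\lambda^{-16}$. Altogether, the expected weight lost is at most $2t/(\eps\lambda^2)+n\lambda^{-16}+nt^{-5}\le t/\lambda$. Hence $\E\, w(I)\ge(\rho(1-\eps)w(V)-t/\lambda)/K$, which implies~\eqref{eq:goal}.

\medskip

\textbf{Claim 2.} The set $I$ satisfies (ii).

\begin{proof}[Subproof]
We may generate the sample $S_\tau$ of the $\tau$-th trial by intersecting the current cell with a fresh $q$-random subset of $V$. The eggs tested by a trial, and their colors, are known before this subset is drawn. Let $c_\tau$ be the color of the egg extended by trial $\tau$ if there is one, and otherwise the color of the egg opened in that round. Thus $c_\tau$ is known at the end of trial $\tau$.

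Attribute each vertex added in an extension to the trial that made the extension. Attribute each vertex of a newly created egg to a trial of that round whose sample contains it. A vertex attributed to $\tau$ lies in $S_\tau$, and its egg is tested by $\tau$ and has color $c_\tau$.

Suppose that $A\subseteq I_c$, and let $\tau$ be the first trial to which a vertex of $A$ is attributed. Then $c=c_\tau$ and $B:=A\cap S_\tau\neq\emptyset$. As $I_c\ne\emptyset$, at most $s:=\lambda^{19}\sqrt t$ trials test an egg of color $c$. So $A\setminus B$ is covered by the samples of the first at most $s$ trials after $\tau$ which test an egg of color $c_\tau$. Given the history up to the end of trial $\tau$, the subsets of $V$ drawn in these trials are independent and $q$-random. So this covering has conditional probability at most $(sq)^{|A\setminus B|}$. The sets $I_c$ are disjoint and there are at most $2n$ trials, whence
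$$\Prob(A\subseteq I)\le\frac{2n}{K}\sum_{\emptyset\ne B\subseteq A}q^{|B|}(sq)^{|A\setminus B|}\le\frac{2n}{Ks}(2sq)^{|A|}.$$
Finally, $2n/(Ks)\le t^{-1/2}$ and $2sq=2t^{-0.465}\le\theta$.
\end{proof}

This completes the proof of the lemma.
\end{proof}

We now round this fractional coloring. For use in the next section, we color a random subset of the vertices from lists.

\begin{lemma}\label{lem:round}
Let $G=(V,E)$ be a graph with no $K_t$-minor and $n\le\lambda t$ vertices. Let $\kappa$ be an integer with $t/\sqrt\lambda\le\kappa\le\eps t$. For $v\in V$, let $L(v)\subseteq[\kappa]$ and
$$0\le p(v)\le(\rho-3\eps)\,(|L(v)|-\eps\kappa)_+/t.$$
If $U$ is a $p$-random subset of $V$, then $G[U]$ is $L$-colorable with probability at least $1-e^{-\sqrt t}$.
\end{lemma}

\begin{proof}
After deleting the vertices with $p(v)=0$, all lists have size at least $\eps\kappa$. Taking an $\frac\eps2$-random set of colors, we find $R\subseteq[\kappa]$ with $|R|\le\eps\kappa$ and $|R\cap L(v)|\ge\eps^2\kappa/4$ for all $v$. Put $L'(v):=L(v)\setminus R$. For $0\le c\le\kappa$ and $W\subseteq V$, let $f_c(W)$ be the least number of vertices whose deletion makes $G[W]$ colorable from the lists $L'(v)\cap[c]$. Adding a vertex to $W$ increases $f_c(W)$ by $0$ or $1$. It suffices to show that $f_\kappa(U)\le\eps^2\kappa/4$ with the stated probability, since the deleted vertices can then be given distinct colors from $R$.

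Take $I$ from Lemma~\ref{lem:spread}, and let $I^c:=\{v\in I: c\in L'(v)\}$. Define $p_0(v):=\lambda^{-2}$ and
$$1-p_c(v):=(1-p_{c-1}(v))\,\Prob(v\notin I^c)\qquad(1\le c\le\kappa).$$
Let $W_c$ be a $p_c$-random subset of $V$, independent of $I$.

\medskip

\textbf{Claim 1.} $\E f_c(W_c)\le\E f_{c-1}(W_{c-1})+t^{-1/6}$ for $1\le c\le\kappa$.

\begin{proof}[Subproof]
Put $W':=W_{c-1}\cup I^c$. Giving color $c$ to $I^c$ shows that $f_c(W')\le f_{c-1}(W_{c-1})$. It remains to compare $W'$ with $W_c$. The functions
$$\phi_A(W):=\prod_{v\in A}\frac{\ind_{v\in W}-p_c(v)}{\sqrt{p_c(v)(1-p_c(v))}}\qquad(A\subseteq V)$$
form an orthonormal basis with respect to the law of $W_c$. Conditioning on $I$ gives
$$\E\phi_A(W')=b_A\prod_{v\in A}\frac{1-p_{c-1}(v)}{\sqrt{p_c(v)(1-p_c(v))}},\qquad\text{where}\quad b_A:=\E\prod_{v\in A}\big(\ind_{v\in I^c}-\Prob(v\in I^c)\big).$$
Each factor in the first product has square at most $2\lambda^2$, because $p_c(v)\ge\lambda^{-2}$ and $\Prob(v\in I)\le\frac12$. We have $b_A=0$ if $|A|=1$. In general, $|b_A|\le\bar b_A:=\E\prod_{v\in A}(\ind_{v\in I}+\Prob(v\in I))$. For $j\ge1$, properties (ii) and (i) of Lemma~\ref{lem:spread} give, respectively,
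$$\max_{|A|=j}\bar b_A\le t^{-1/2}(2\theta)^j\qquad\text{and}\qquad\sum_{|A|=j}\bar b_A\le\E\big[(|I|+\E|I|)^j\big]\le(2\lambda^{19})^j.$$
Therefore
$$\sum_{A\ne\emptyset}(\E\phi_A(W'))^2\le t^{-1/2}\sum_{j\ge2}(8\lambda^{21}\theta)^j\le t^{-1.35}.$$
By the Efron--Stein inequality, $f_c(W_c)$ has variance at most $n$. Expanding $f_c$ in the basis and applying Cauchy--Schwarz, we obtain $|\E f_c(W')-\E f_c(W_c)|\le\sqrt{n\,t^{-1.35}}\le t^{-1/6}$.
\end{proof}

Since $f_0(W)=|W|$, the claim gives $\E f_\kappa(W_\kappa)\le n\lambda^{-2}+\kappa t^{-1/6}\le2t/\lambda$. Put $x:=(\rho-2\eps)/t$, so that $x\kappa\le\eps$. Apart from the at most $t/(\eps\lambda)$ exceptions in Lemma~\ref{lem:spread}(iii), every vertex satisfies
$$p_\kappa(v)\ge1-(1-x)^{|L'(v)|}\ge(1-\eps)x|L'(v)|\ge p(v).$$
By monotonicity, $\E f_\kappa(U)\le(2+1/\eps)t/\lambda$. By McDiarmid's inequality, $f_\kappa(U)\le(3+1/\eps)t/\lambda\le\eps^2\kappa/4$ with probability at least $1-\exp(-2t/\lambda^3)\ge1-e^{-\sqrt t}$.
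\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:small}]
Let $\kappa:=\lfloor\eps t\rfloor$ and $m:=\lceil t/((\rho-3\eps)(1-\eps)\kappa)\rceil$. Place each vertex in one of $m$ classes, uniformly and independently. By Lemma~\ref{lem:round} with all lists equal to $[\kappa]$, with positive probability all classes are $\kappa$-colorable. This uses $m\kappa\le(1/\rho+O(\eps))t$ colors, and $\eps$ was arbitrary.
\end{proof}

\section{Proofs of Theorem~\ref{thm:main} and Theorem~\ref{thm:graphs}}\label{sec:large}

We need three results from the literature. The third is the case of balls of radius one in the cited theorem.

\begin{theorem}[Kostochka~\cite{kostochka}, Thomason~\cite{thomason}]\label{thm:kt}
A graph with $n$ vertices and no $K_t$-minor has $O(t\sqrt{\log t}\,n)$ edges. In particular, for large $t$ it has at most $nt\log t$ edges.
\end{theorem}

\begin{theorem}[Norin and Postle~\cite{np}, Theorem~3.2]\label{thm:np}
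There is an absolute constant $C$ such that, for $t\ge3$, every bipartite graph with parts $A,B$ and no $K_t$-minor has at most $Ct\sqrt{\log t}\sqrt{|A||B|}+(t-2)(|A|+|B|)$ edges.
\end{theorem}

\begin{theorem}[Conroy and Filtser~\cite{cf}, Theorem~1]\label{thm:cf}
There is an absolute constant $C$ such that, for $t\ge3$ and $R\ge C$, every graph $G$ with no $K_t$-minor has a random vertex partition with the following properties. Any two vertices in the same part are at distance at most $R$ in $G$. Each vertex lies in the same part as all of its neighbors with probability at least $1-(C\log t)/R$.
\end{theorem}

We use the parameters
$$M:=1/\eps,\qquad b:=2\log^2t,\qquad\Delta:=8b^{M+1}t\log t,\qquad n_0:=\exp(\log^3t),$$
$$\beta:=\frac{2\Delta}{\eps^2t},\qquad d:=\frac{\eps^2t}{4\beta^M\log_2n_0},\qquad m:=M\lceil\log^4t\rceil.$$
The quantities $\Delta/t$, $t/d$, $m$ and $\log n_0$ are \emph{polylogarithmic}, that is, bounded by a power of $\log t$ which depends only on $\eps$. In particular, they are smaller than any fixed positive power of $\lambda$.

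We first show that expanders with no $K_t$-minor are small. Krivelevich and Nenadov~\cite{kn} proved sharper results of this kind under stronger expansion assumptions.

\begin{lemma}\label{lem:expander}
Let $G=(V,E)$ be a graph with no $K_t$-minor, maximum degree at most $\Delta$ and $n\le n_0$ vertices. If $e(A,V\setminus A)\ge d|A|$ whenever $|A|\le n/2$, then $n\le\lambda t$.
\end{lemma}

\begin{proof}
Suppose that $n>\lambda t$, and put $\varphi:=d/\Delta$ and $r:=2\lceil7\varphi^{-1}\log n\rceil$. Both $1/\varphi$ and $r$ are polylogarithmic.

\medskip

\textbf{Claim 1.} If $|X|\le\varphi^2n/1000$, then there is a set $C_X\subseteq V\setminus X$ such that $|V\setminus C_X|\le\varphi n/100$ and $G[C_X]$ has diameter at most $r$.

\begin{proof}[Subproof]
Let $A\subseteq V\setminus X$ be maximal subject to $|A|\le3n/4$ and $e(A,V\setminus(X\cup A))\le d|A|/6$. Put $C_X:=V\setminus(X\cup A)$. From $d|A|/3\le e(A,V\setminus A)\le d|A|/6+\Delta|X|$ we get $|A|\le6|X|/\varphi$, which gives the bound on $|V\setminus C_X|$. By maximality, every non-empty $B\subseteq C_X$ with $|B|\le n/2$ satisfies $e(B,C_X\setminus B)>d|B|/6$, and so has at least $\varphi|B|/6$ neighbors in $C_X\setminus B$. Hence every ball of radius $r/2$ in $G[C_X]$ has more than $n/2$ vertices, and any two such balls meet.
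\end{proof}

Let $s:=\lceil\lambda^{1/3}\rceil$ and $k:=\lfloor\varphi^2n/(1000sr)\rfloor$, and note that $s^2\Delta\le n$. Choose $k$ groups of $s$ \emph{terminals} each, all uniformly and independently from $V$. We process the groups in order and build disjoint connected sets. Let $X$ be the union of the sets built so far. A terminal of the current group is \emph{lost} if it lies outside $C_X$. We join the remaining terminals of the group, if there are any, into a connected subset of $C_X$ with at most $sr$ vertices. Thus $|X|\le ksr$ throughout, and Claim~1 always applies. Since $X$ depends only on earlier groups, at most $\varphi ks/100$ terminals are lost in expectation.

Two terminals are adjacent with some probability $p\ge d/n$. Two distinct pairs of terminals are both adjacent with probability at most $p\Delta/n$. So two given groups are joined by an edge with probability at least $s^2p-\binom{s^2}{2}p\Delta/n\ge s^2d/(2n)$. The expected number of joined pairs of groups is thus at least $k^2s^2d/(5n)$.

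The quantity $ks\Delta/n$ is at least $t$ divided by a polylogarithmic factor. By Chernoff's inequality, with probability at least $1-n^{-3}$ every vertex is adjacent to at most $2ks\Delta/n$ terminals. The lost terminals therefore destroy at most $k^2s^2d/(50n)+1$ joined pairs in expectation. Hence, for some outcome, contracting our sets gives a minor with at most $k$ vertices and at least $k^2s^2d/(10n)$ edges. But $ks^2d/(10n)$ is at least $st$ divided by a polylogarithmic factor, so it exceeds $t\log t$. This contradicts Theorem~\ref{thm:kt}.
\end{proof}

The next lemma gives a guarantee for each single vertex. Grouping weights by scale, as we do in its proof, is a known device in the study of hyperfiniteness; compare~\cite{elek}.

\begin{lemma}\label{lem:ordered}
Let $G=(V,E)$ be a graph with no $K_t$-minor, maximum degree at most $\Delta$ and at most $n_0$ vertices. There is a random ordered partition of $V$ into \emph{pieces} of size at most $\lambda t$ such that each vertex has, with probability at least $1-3\eps$, at most $\eps t$ neighbors in earlier pieces.
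\end{lemma}

\begin{proof}
By the minimax theorem, it suffices to find, for any positive weights $w$, one ordered partition in which the vertices with more than $\eps t$ neighbors in earlier pieces have total weight at most $3\eps w(V)$.

Let the \emph{rank} of $v$ be $\lfloor\log_\beta w(v)\rfloor$. Divide the integers into intervals of length $M$, shifted so that the vertices whose rank is the largest element of its interval have total weight at most $\eps w(V)$. Call these vertices \emph{top vertices}. The vertices with rank in one interval form a \emph{class}, and we order the classes by decreasing weights. If $v$ is not a top vertex, then each neighbor $u$ of $v$ in an earlier class has $w(u)\ge\beta w(v)$. So the non-top vertices with more than $\eps t/2$ neighbors in earlier classes have total weight at most $\frac2{\eps t}\sum_u\Delta w(u)/\beta=\eps w(V)$.

Now consider a class $W$. Starting from $\{W\}$, split a part $P$ into $A$ and $P\setminus A$ whenever $|A|\le|P|/2$ and $e(A,P\setminus A)<d|A|$. The final parts are our pieces, in any order. They have size at most $\lambda t$ by Lemma~\ref{lem:expander}. Each vertex lies on the smaller side of at most $\log_2n_0$ splits, so at most $d|W|\log_2n_0$ edges join distinct pieces of $W$. At most $\eps\beta^{-M}|W|$ vertices are therefore incident with more than $\eps t/2$ such edges. The weights in $W$ differ by a factor of at most $\beta^M$, so these vertices have total weight at most $\eps w(W)$. Adding up the three kinds of exceptional vertices proves the lemma.
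\end{proof}

For the rest of this section, $G=(V,E)$ is a graph with no $K_t$-minor, of arbitrary order. We next separate the vertices of very different degrees. A related decomposition underlies the defective coloring theorem of Edwards, Kang, Kim, Oum and Seymour~\cite{ekkos}.

\begin{lemma}\label{lem:levels}
One can give each vertex $v$ an integer \emph{level} $\ell(v)\ge0$ such that
\begin{enumerate}[(L1)]
\item $v$ has at most $(1+\eps)t$ neighbors of level at least $\ell(v)+2$, and
\item $v$ has at most $\Delta$ neighbors of level at least $\ell(v)-M$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $X\subseteq V$, let $\Gamma(X)$ be the set of vertices with more than $(1+\eps)t$ neighbors in $X$. Theorem~\ref{thm:np}, applied to the edges between $A:=\Gamma(X)\setminus X$ and $X$, gives $\eps|A|\le C\sqrt{|A||X|\log t}+|X|$. Hence $|A|=O(\eps^{-2}\log t)|X|$, and so $|\Gamma(X)|\le\frac b2|X|$.

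Start with all levels equal to $0$. While some vertex violates (L1) or (L2), raise its level by one. We show that this stops. At any moment, let $V_i:=\{v:\ell(v)\ge i\}$ for $i\in\mathbb Z$. These sets only grow over time. For $i\ge0$, every vertex of $V_{i+1}$ was once raised from level $i$. It therefore lies in $\Gamma(V_{i+2})$ or has degree above $\Delta$ in $G[V_{i-M}]$. By Theorem~\ref{thm:kt},
$$|V_{i+1}|\le\frac b2|V_{i+2}|+\frac{|V_{i-M}|}{4b^{M+1}}.$$
With $\nu:=\max_{i\in\mathbb Z}b^i|V_i|$, this gives $b^{i+1}|V_{i+1}|\le\frac34\nu$ for all $i\ge0$. So the maximum is attained at $i=0$, and $\nu=|V|$. Thus no level ever exceeds $\log_b|V|$.
\end{proof}

Fix such levels. For $j\in[m]$, divide the integers into intervals of length $M$ whose largest elements are congruent to $j$ modulo $M$. The vertices with level in one such interval form a \emph{$j$-window}. The $j$-windows are ordered by their levels.

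\begin{lemma}\label{lem:blocks}
For each $j\in[m]$ there is a family of disjoint vertex sets, called \emph{$j$-blocks}, such that the following hold.
\begin{enumerate}[(B1)]
\item Every $j$-block has at most $n_0$ vertices and lies in one $j$-window. Distinct $j$-blocks in the same $j$-window are not adjacent.
\item Every block has an ordered partition into pieces of size at most $\lambda t$ in which each vertex has at most $\eps t$ neighbors in earlier pieces.
\item If $v$ lies in a $j$-block, then all vertices in higher $j$-windows have level at least $\ell(v)+2$.
\item Every vertex lies in a $j$-block for at least $(1-6\eps)m$ values of $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $G'$ be the spanning subgraph of $G$ formed by the edges $uv$ with $|\ell(u)-\ell(v)|\le M$. It contains all edges inside windows, and by (L2) it has maximum degree at most $\Delta$. Apply Theorem~\ref{thm:cf} to $G'$ with $R:=\lceil C\eps^{-1}\log t\rceil$, and let $\mu(Q)$ be the probability that $Q$ is a part. Then $\sum_{Q\ni v}\mu(Q)=1$ for every $v$. Balls of radius $R$ in $G'$ have at most $\Delta^{R+1}\le n_0$ vertices, so $|Q|\le n_0$ whenever $\mu(Q)>0$.

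We make this distribution local with exponential clocks, in the manner of Kleinberg and Tardos~\cite{kt}. Independently for each $j\in[m]$ and each $Q$ with $\mu(Q)>0$, draw an exponential random variable of rate $\mu(Q)$. Also draw independently, for each $j$-window $W$, an ordered partition of $G[Q\cap W]$ according to Lemma~\ref{lem:ordered}. Let $Q_j(v)$ be the set containing $v$ whose $j$-th exponential variable is smallest. Then $\Prob(Q_j(v)=Q)=\mu(Q)$ for $Q\ni v$.

Call a vertex $v$ in the $j$-window $W$ \emph{$j$-good} if $Q_j(v)$ contains all $G'$-neighbors of $v$, and $v$ has at most $\eps t$ neighbors in earlier pieces of the partition of $Q_j(v)\cap W$ drawn for $j$. This has probability at least $1-4\eps$, independently for different $j$. By Hoeffding's inequality, the event that $v$ fails to be $j$-good for more than $5\eps m$ values of $j$ has probability at most $\exp(-2\eps^2m)\le1/(en_0)$. It depends only on the choices made for sets containing $v$. It is therefore mutually independent of the events of all vertices at distance more than $R$ from $v$ in $G'$. By the local lemma, we can fix an outcome in which none of these events occurs.

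For each $Q$ and each $j$-window $W$, form a $j$-block from the $j$-good vertices $v\in W$ with $Q_j(v)=Q$ and $\ell(v)\not\equiv j\pmod M$. Then (B2) and (B3) are immediate. The congruence excludes a given vertex for exactly $\eps m$ values of $j$, which gives (B4). If two $j$-good vertices $u,v\in W$ are adjacent, then each of $Q_j(u)$ and $Q_j(v)$ contains both of them. Hence $Q_j(u)=Q_j(v)$, and (B1) follows.
\end{proof}

We can now color $G$.

\begin{proof}[Proof of Theorem~\ref{thm:graphs}]
Put $\kappa:=\lceil(1+1/\rho+60\eps)t/m\rceil$, so that $t/\sqrt\lambda\le\kappa\le\eps t$. Take $m$ disjoint \emph{palettes} of $\kappa$ colors each. We show that $G$ can be properly colored with these $m\kappa\le(1+1/\rho+61\eps)t$ colors. This suffices, as $1+1/\rho=\frac12(5+\sqrt3)$ and $\eps$ can be arbitrarily small.

\medskip

\textbf{Claim 1.} Let $Q$ be a block whose vertices have lists $L(v)$ from one palette, and put $p(v):=(\rho-3\eps)(|L(v)|-2\eps\kappa)_+/t$. A $p$-random subset of $Q$ fails to be $L$-colorable with probability at most $2n_0e^{-\sqrt t}$.

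\begin{proof}[Subproof]
We have $p(v)\le\kappa/(2t)$ for all $v$. By (B2) and Hoeffding's inequality, a given vertex has more than $\eps\kappa$ selected neighbors in earlier pieces with probability at most $e^{-\sqrt t}$. Reveal and color the pieces in order, deleting from each list the colors of the neighbors in earlier pieces. If no vertex of the current piece has lost more than $\eps\kappa$ colors, then Lemma~\ref{lem:round} applies to this piece with the reduced lists. It then fails with conditional probability at most $e^{-\sqrt t}$. The claim follows by a union bound over the vertices and the pieces.
\end{proof}

We process the levels from the highest to the lowest. When its level is processed, a vertex chooses one index $j$ such that it lies in a $j$-block. We \emph{open} a $j$-window just before its first level is processed. Just after its last level is processed, we will color from palette $j$ all of its vertices that chose $j$.

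When a $j$-window is opened, all vertices that chose $j$ in higher $j$-windows are thus already colored. For each $v$ in a $j$-block of this window, let $L_j(v)$ be palette $j$ without the colors of the neighbors of $v$ in higher $j$-windows. Put
$$p_j(v):=(\rho-3\eps)(|L_j(v)|-2\eps\kappa)_+/t,$$
and put $p_j(v):=0$ if $v$ is in no $j$-block. All $m$ numbers $p_j(v)$ are defined by the time we reach level $\ell(v)$.

\medskip

\textbf{Claim 2.} $\sum_jp_j(v)\ge1$ for every vertex $v$.

\begin{proof}[Subproof]
By (B3), a neighbor of $v$ that removes a color from some $L_j(v)$ has level at least $\ell(v)+2$. Each neighbor has only one color, so by (L1) at most $(1+\eps)t$ colors are removed in total. With (B4) and $\eps\le\frac1{100}$ we get
$$\sum_jp_j(v)\ge\frac{\rho-3\eps}{t}\big((1-8\eps)m\kappa-(1+\eps)t\big)\ge(\rho-3\eps)\Big(\frac1\rho+27\eps\Big)\ge1.\qedhere$$
\end{proof}

For a $j$-block $Q$ in an open window, consider the following random subset of $Q$. It contains the processed vertices that chose $j$, and it contains each unprocessed vertex $v$ independently with probability $p_j(v)$. Let $\pi(Q)$ be the probability that this set is not $L_j$-colorable. When the window is opened, $\pi(Q)\le2n_0e^{-\sqrt t}$ by Claim~1.

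To process a level, let each of its vertices $v$ independently choose $j$ with probability $p_j(v)/\sum_ip_i(v)$. By Claim~2 this is at most $p_j(v)$. Subsets of colorable sets are colorable, so the expected new value of $\pi(Q)$ is at most the old value. By Markov's inequality, the new value exceeds $3mn_0$ times the old one with probability at most $1/(3mn_0)$. This event depends only on the choices made in $Q$, and $Q$ meets fewer than $mn_0$ other blocks. By the local lemma, we can fix the choices on this level so that the event occurs for no block.

A window has at most $M$ levels. Once they are all processed, each of its blocks satisfies
$$\pi(Q)\le(3mn_0)^M\cdot2n_0e^{-\sqrt t}<1.$$
No randomness is left in $Q$ at this point, so $\pi(Q)=0$. We can therefore $L_j$-color the vertices of $Q$ that chose $j$, as promised.

In the end every vertex is colored. Consider two adjacent vertices that chose the same index $j$. If they lie in the same $j$-window, then by (B1) they lie in the same block and have different colors. Otherwise their colors differ by the definition of $L_j$. Hence the coloring is proper.
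\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorems~\ref{thm:steiner} and~\ref{thm:graphs}, $h(t)\le2g(t)\le(5+\sqrt3+o(1))t$.
\end{proof}

\section{Applications}\label{sec:applications}

We prove the three parts of Corollary~\ref{cor:applications} by combining our bounds with known reductions. Let $t$ be large enough that $h(t)\le2g(t)<7t$.

\subsection{Highly edge-connected branch-sets}
Single vertices count as $k$-edge-connected here. Given a graph $G$, let $H$ be the hypergraph on $V(G)$ whose hyperedges are the sets of at least two vertices that induce $k$-edge-connected subgraphs. Steiner~\cite[Section~4.1]{steiner} showed that $\chi(G)\le k\chi(H)$, and that every $K_t$-minor model in $H$ is a model in $G$ of the kind described in (a). If $\chi(G)>7kt$, then $\chi(H)>h(t)$, so $H$ has such a model. This proves (a).

\subsection{Strong minors in digraphs}
A \emph{strong complete minor} of order $t$ consists of $t$ disjoint strongly connected vertex sets with arcs in both directions between any two of them. The \emph{dichromatic number} is the least number of acyclic sets that cover all vertices. A digraph with no strong complete minor of order $t$ has dichromatic number at most $h(t)$, by~\cite[Section~4.3]{steiner}; the bound $2g(t)$ is due to M\'esz\'aros and Steiner~\cite{ms}. This proves (b).

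\subsection{Odd minors}
An \emph{odd $K_t$-minor} consists of $t$ disjoint trees, each properly colored with the same two colors, such that any two trees are joined by a monochromatic edge. Steiner~\cite{odd} proved that every graph with no odd $K_t$-minor is $2g(t)$-colorable. This proves (c).

\begin{thebibliography}{99}

\bibitem{cf} J.~Conroy and A.~Filtser, How to protect yourself from threatening skeletons: optimal padded decompositions for minor-free graphs, arXiv:2504.00278.

\bibitem{del} M.~Delcourt and L.~Postle, Reducing linear Hadwiger's conjecture to coloring small graphs, \emph{J. Amer. Math. Soc.} 38 (2025).

\bibitem{ekkos} K.~Edwards, D.~Y. Kang, J.~Kim, S.~Oum and P.~Seymour, A relative of Hadwiger's conjecture, \emph{SIAM J. Discrete Math.} 29 (2015).

\bibitem{elek} G.~Elek, Uniform local amenability implies Property A, \emph{Proc. Amer. Math. Soc.} 149 (2021).

\bibitem{fknp} K.~Frankston, J.~Kahn, B.~Narayanan and J.~Park, Thresholds versus fractional expectation-thresholds, \emph{Ann. of Math.} 194 (2021).

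\bibitem{hadwiger} H.~Hadwiger, \"Uber eine Klassifikation der Streckenkomplexe, \emph{Vierteljschr. Naturforsch. Ges. Z\"urich} 88 (1943).

\bibitem{kt} J.~Kleinberg and \'E.~Tardos, Approximation algorithms for classification problems with pairwise relationships: metric labeling and Markov random fields, \emph{J. ACM} 49 (2002).

\bibitem{kostochka} A.~V. Kostochka, Lower bound of the Hadwiger number of graphs by their average degree, \emph{Combinatorica} 4 (1984).

\bibitem{kn} M.~Krivelevich and R.~Nenadov, Complete minors in graphs without sparse cuts, \emph{Int. Math. Res. Not.} (2021).

\bibitem{ms} T.~M\'esz\'aros and R.~Steiner, Complete minors in digraphs with given dichromatic number, arXiv:2101.04590.

\bibitem{np} S.~Norin and L.~Postle, Connectivity and choosability of graphs with no $K_t$ minor, arXiv:2004.10367.

\bibitem{ns} S.~Norin and R.~Steiner, A proof of the linear Hadwiger conjecture, arXiv:2610.05291.

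\bibitem{openai1} OpenAI, A counterexample to Hadwiger's conjecture, preprint (2026), \url{https://github.com/openai/math}.

\bibitem{openai2} OpenAI, A linear list-coloring bound in terms of the Hadwiger number, preprint (2026), \url{https://github.com/openai/math}.

\bibitem{pw} L.~Postle and D.~R. Wood, Every $K_{t+1}$-minor-free graph is $30t$-colourable, arXiv:2612.07294. Section numbers refer to the version of December 7, 2026, which proves the bound $200t$.

\bibitem{rs} B.~Reed and P.~Seymour, Fractional colouring and Hadwiger's conjecture, \emph{J. Combin. Theory Ser. B} 74 (1998).

\bibitem{odd} R.~Steiner, Asymptotic equivalence of Hadwiger's conjecture and its odd minor-variant, \emph{J. Combin. Theory Ser. B} 155 (2022).

\bibitem{steiner} R.~Steiner, Coloring hypergraphs with excluded minors, arXiv:2206.13635.

\bibitem{thomason} A.~Thomason, An extremal function for contractions of graphs, \emph{Math. Proc. Cambridge Philos. Soc.} 95 (1984).

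\end{thebibliography}

\end{document}
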